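\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\pp}{\mathfrak{p}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\lc}{lc}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}

\begin{document}

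\title[Entire curves and semi-negative curvature]{Entire curves in manifolds with semi-negative holomorphic sectional curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Green--Griffiths--Lang conjecture, in every dimension, for projective K\"ahler manifolds of semi-negative holomorphic sectional curvature and for all of their subvarieties. The Zariski closure of any entire curve is a totally geodesic flat torus. The flat tori in a subvariety $X$ fill up a Zariski closed set, which is proper exactly when $X$ is of general type, and $X$ is Kobayashi hyperbolic modulo this set. The metric is only assumed to be smooth.
\end{abstract}

\maketitle

\section{Introduction}

Throughout this paper, $M$ is a projective manifold with a K\"ahler metric $\omega$ of holomorphic sectional curvature $H\leq 0$. In \cite{HLWZ}, Heier, Lu, Wong and Zheng split a finite \'etale cover of $M$ into a flat abelian variety and a factor of maximal nef dimension. Their conjecture that the second factor has ample canonical bundle has just been proved in \cite{QWWZ}.

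These results account for the flat tori that cover $M$. They leave open the question from which the interest in $H$ originates: where are the entire curves, that is, the non-constant holomorphic maps $\CC\to M$? If $H<0$, there are none. If $H\leq0$ and $M$ is of general type, the Green--Griffiths--Lang conjecture predicts that they all lie in one proper subvariety. We prove this and identify the subvariety. We begin with the objects that make it up.

\begin{definition}
A {\em flat line} is a holomorphic isometric immersion $\CC\to M$. A {\em flat torus} is the image of a holomorphic immersion $B\to M$ of a non-zero abelian variety. For a closed subvariety $X\subset M$, the {\em flat locus} $Z(X)$ is the union of the flat tori contained in $X$.
\end{definition}

Since $H\leq 0$, these immersions are automatically totally geodesic and induce flat metrics.

\begin{example}
Let $E$ be an elliptic curve in an abelian threefold, and let $M$ be a general surface of high degree containing $E$. A flat metric on the threefold induces a metric with $H\leq 0$ on $M$. Here $K_M$ is ample, so no torus factor splits off, and yet $Z(M)\neq\emptyset$.
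\end{example}

Our first result carries the splitting theorem over to subvarieties with arbitrary singularities. A point counts as a variety of general type.

\begin{theorem}\label{split}
Let $Y\subset M$ be an irreducible subvariety. Then its normalization has a finite \'etale cover $A\times N$, where $A$ is an abelian variety and the image of $\{0\}\times N$ in $M$ is of general type.
\end{theorem}

Next, we show that flat lines close up, and that finitely many families of tori account for all of them.

\begin{theorem}\label{closing}
Let $X\subset M$ be a closed subvariety. Then the Zariski closure of each flat line in $X$ is a flat torus, and $Z(X)$ is Zariski closed.
\end{theorem}

This does not yet locate an arbitrary entire curve, because Brody's reparametrization loses track of the position of the curve. That is achieved by our main theorem, which is a Schwarz lemma away from the flat locus.

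\begin{theorem}\label{main}
Let $X\subset M$ be a closed subvariety. There is a constant $C$ such that every holomorphic map $f$ from the unit disc to $X$ satisfies
$$|f'(0)|^2\leq C\Big(1+\log^+\frac{1}{\operatorname{dist}(f(0),Z(X))}\Big).$$
In particular, $X$ is Kobayashi hyperbolic modulo $Z(X)$, and $Z(X)$ contains every entire curve in $X$.
\end{theorem}

\begin{corollary}\label{ggl}
{\rm (1)} If $X\subset M$ is irreducible and of general type, then all entire curves in $X$ lie in the proper subvariety $Z(X)$. So do all subvarieties of $X$ that are not of general type.

{\rm (2)} The Zariski closure of any entire curve in $M$ is a flat torus.
\end{corollary}

Part (1) follows from the three theorems, since a variety of general type is not covered by tori. For (2), apply Theorem \ref{split} to the Zariski closure and lift the curve to $A\times N$. Its projection is Zariski dense in the image of $\{0\}\times N$, so $N$ is a point by (1).

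Recall from \cite{HLWZ} that a tangent vector is {\em truly flat} if it lies in the kernel of the curvature tensor. By Lemma \ref{tori} below, the tori of a family covering $M$ have truly flat tangent vectors. This gives a criterion that can be checked at one point.

\begin{corollary}
If some point of $M$ has no non-zero truly flat vector, for instance if $H$ is quasi-negative, then $M$ is Kobayashi hyperbolic modulo a proper subvariety.
\end{corollary}

Let us place these statements in the literature. When $M$ is an abelian variety, Theorem \ref{split} is due to Ueno, Corollary \ref{ggl} is the theorem of Bloch, Ochiai and Kawamata \cite{Och,Kaw}, and hyperbolicity modulo $Z(X)$ is due to Yamanoi \cite{Yam}. Those proofs use the group law, for which there is no substitute on a general $M$. Kobayashi \cite{Kob} observed that entire curves with bounded derivative are flat when $H\leq0$. The conjecture is known for weakly K\"ahler hyperbolic manifolds \cite{BDET}, and the much stronger hypothesis of non-positive Riemannian sectional curvature is treated in \cite{NPC}. Without curvature assumptions, Guo, Hou and Xie \cite{GHX} have very recently proved the conjecture for surfaces, extending McQuillan's work \cite{McQ}. It remains open in higher dimensions.

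The works \cite{WY,DT,Gue,QWWZ} go in the other direction, from curvature to positivity of the canonical bundle. Our proof of Theorem \ref{split} combines the method of \cite{QWWZ} with Guenancia's treatment of singularities \cite{Gue}. We do not use the recently announced proof of the Abundance Conjecture \cite{OAI}.

The main new point is the following. Along a flat torus, the normal directions of degree zero generate a formal subvariety of $M$. We show that it is algebraic and is swept out by tori. A large, almost flat disc of radius $r$ near the torus is then forced to lie within $e^{-cr^2}$ of this subvariety, which leads to Theorems \ref{closing} and \ref{main}. The algebraicity proof uses Demailly's probabilistic count of jet differentials \cite{Dem}, Miyaoka's slope criterion for integrability, and Siegel's lemma. As in \cite{McQ,GHX}, the final contradiction comes from the Bott connection of a foliation on a jet space.

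\section{Proofs of the theorems}

We write $R$ for the curvature tensor, $\nabla$ for the K\"ahler connection, and $D(r)$ for the disc of radius $r$. An {\em immersion} of complex spaces is a map that is locally a closed embedding. A holomorphic map $f$ from a plane domain to $M$ satisfies, where $f'\neq0$,
$$\partial_z\partial_{\bar z}\log|f'|^2=-H(f')|f'|^2+|(\nabla_z f')^\perp|^2/|f'|^2\geq 0 .$$
So $\log|f'|$ is subharmonic. If $f$ is entire with bounded derivative, it follows that $|f'|$ is constant, $\nabla f'=0$ and $H(f')=0$. By \cite[Lemma 2.1(1)]{HLWZ}, the bundle $f^*TM$ then has semi-negative curvature. In particular, $M$ has no rational curves.

Let $e:B\to M$ be a holomorphic map from an abelian variety. Applying the above to the lines in $B$, we get $\nabla de=0$, so $e$ factors through an immersion of a quotient of $B$. Moreover, $e^*TM$ is Griffiths semi-negative, so its holomorphic sections are parallel. We call $v\in\Lie B$ {\em dense} if it is tangent to no proper abelian subvariety.

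\begin{lemma}\label{tori}
Up to isomorphism, only countably many abelian varieties immerse in $M$. Let $e:B\to X$ be an immersion, and let $\mathcal H$ be its connected component in $\Hom(B,X)_{\rm red}$. Put
$$N=\{y\in\mathcal H: y^*\OO(1)\cong e^*\OO(1)\},\qquad P=B\times N.$$
Then $P$ is projective and finite \'etale over $\mathcal H$, and the evaluation $P\to X$ is an immersion. The vector field $\xi_v$ on $P$ given by $v\in\Lie B$ has constant length, and for Zariski tangent vectors $w,w_i$ of $P$,
\begin{equation}\label{null}
\nabla_w\xi_v=0,\qquad R(\xi_v,\overline{w}_1,w_2,\overline{w}_3)=0 .
\end{equation}
\end{lemma}

\begin{proof}
Immersed abelian varieties form countably many algebraic families. In a smooth family, each element of the lattice is represented by closed geodesics of $M$, whose length is constant by the first variation formula. The periods of $\omega$ are constant too. Hence the flat metric and the complex structure are constant.

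This proves the first claim, and shows that the quasi-projective variety $\mathcal H$ is compact. The map $\mathcal H\to\Pic B$, $y\mapsto y^*\OO(1)$, is equivariant with respect to an isogeny, and $P\to\mathcal H$ is the pull-back of this isogeny.

A tangent vector to $\mathcal H$ at $y$ is a holomorphic, hence parallel, section $w$ of $y^*TM$. So evaluation is an immersion, $\nabla_w\xi_v=\nabla_{\xi_v}w=0$, and $R(\xi_v,\overline{\xi}_v,w,\overline w)=0$. Now apply \cite[Lemma 2.1(2)]{HLWZ}, which is a statement of linear algebra, to the restriction of $R$ to a tangent space of $P$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{split}.}
It suffices to show that $Y$ is a union of flat tori if it is not of general type. Indeed, Lemma \ref{tori} then gives a surjective immersion $B\times N_0\to Y$ with $N_0$ irreducible. A surjective immersion of irreducible projective varieties maps branches isomorphically to branches, so it induces an \'etale map of normalizations. Apply this to $B\times N_0\to Y$ and to the map from $N_0$ onto its image, and conclude by induction on the dimension.

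Let $d=\dim Y$, and let $Y'\to Y$ be a terminal relative minimal model \cite{BCHM}. As $Y$ has no rational curves, $K_{Y'}$ is nef by the cone theorem. On a resolution $\widetilde Y$ of $Y'$, write $K_{\widetilde Y}=L+E$, where $L$ is the pull-back of $K_{Y'}$ and $E=\sum c_iE_i\geq0$ is exceptional. Let $h:\widetilde Y\to M$ be the natural map. The polynomial $V(\epsilon)=(L+\epsilon h^*\omega)^d$ vanishes at $0$ to some order $m\geq1$.

Fix a K\"ahler form $\omega_0$ on $\widetilde Y$ and Hermitian metrics on $\OO(E_i)$, with curvatures $\Theta_i$ and canonical sections $s_i$. For $\eta,\tau>0$, the Aubin--Yau theorem gives a K\"ahler form $\omega_\epsilon$ in the class $L+\epsilon h^*\omega+\eta\omega_0$ with
$$\Ric\omega_\epsilon=-\omega_\epsilon+\epsilon h^*\omega+\eta\omega_0-\chi,\qquad \chi=\sum c_i\big(\Theta_i+dd^c\log(|s_i|^2+\tau)\big).$$
The form $\chi^+=\chi+C\sum\tau(|s_i|^2+\tau)^{-1}\omega_0$ is semi-positive. For fixed $\epsilon$ and $\eta$, the estimates of \cite{Yau} bound $\omega_\epsilon$ from above uniformly in $\tau$. Also $E\cdot(L+\epsilon h^*\omega)^{d-1}=0$. Let $\mu_\epsilon$ be the probability measure proportional to $\omega_\epsilon^d$. Choosing $\tau\ll\eta\ll\epsilon$, we get $\int\tr_{\omega_\epsilon}\chi^+\,d\mu_\epsilon\to0$ as $\epsilon\to0$.

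Let $a_1\geq\dots\geq a_d$ be the eigenvalues of $\epsilon h^*\omega$ with respect to $\omega_\epsilon$, and put $a_{d+1}=0$. The mean of their $k$-th elementary symmetric function is $\epsilon^kV^{(k)}/(k!V)+o(1)$, which tends to $\binom mk$. So the mean of $\sum a_i$ tends to $m$, and that of $a_{m+1}$ tends to $0$.

Put $s=|dh|^2$ and $\Pi=dh\circ dh^*/s$, a semi-positive endomorphism of $h^*TM$ of trace one. Put $\mathcal S(\Pi)=-\sum R_{i\bar ij\bar j}\pi_i\pi_j$, computed in an eigenbasis with eigenvalues $\pi_i$. By Berger's averaging formula, $\mathcal S(\Pi)\geq0$, with equality only if $H$ vanishes on the image of $\Pi$. We have
$$\nabla^{1,0}\Pi=(\nabla dh-\partial\log s\otimes dh)\circ dh^*/s,$$
so the Chern--Lu formula gives
$$\Delta_{\omega_\epsilon}\log s\geq|\nabla^{1,0}\Pi|^2_{\omega_\epsilon}+s\,\mathcal S(\Pi)-1+\frac{\sum a_i^2}{\sum a_i}-\tr_{\omega_\epsilon}\chi^+ .$$
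The fraction is at least $(\sum a_i-2d\,a_{m+1})/m$, whose mean tends to $1$. We integrate, using $\log(s+\delta)$ with $\delta\to0$ at the zeros of $s$, and find
\begin{equation}\label{chernlu}
\int\big(|\nabla\Pi|^2_{\omega_\epsilon}+s\,\mathcal S(\Pi)\big)\,d\mu_\epsilon\longrightarrow0 .
\end{equation}

Write $\mu_\epsilon=e^{\psi}\omega_0^d$. The functions $\psi$ are uniformly quasi-plurisubharmonic, hence bounded above and bounded in $L^1$. The cut-off $\beta=\max(0,1+\psi/k)$ therefore has $\int|1-\beta|+\int|d\beta|^2=O(1/k)$. As $\int\omega_\epsilon\wedge\omega_0^{d-1}$ is bounded, \eqref{chernlu} and the Cauchy--Schwarz inequality give $\nabla(\beta\Pi)\to0$ in $L^1(\omega_0)$ if $k\to\infty$ slowly. So a subsequence of $\Pi$ converges almost everywhere to a parallel endomorphism $\Pi_0$. Since $\int\omega_\epsilon^d\to0$, we have $s\to\infty$ in measure, whence $\mathcal S(\Pi_0)=0$.

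The image $\cE\neq0$ of $\Pi_0$ is a parallel subbundle of $h^*TM$ on which $H$ vanishes. On a smooth Zariski open set $Y^\circ\subset Y$ it is tangent to $Y$, so it defines a flat local de Rham factor, totally geodesic in $M$. Thus $\cE$ is Hermitian flat. Its parallel sections are constant on connected fibers of $h$, so it descends to the normalization $Y^\nu$.

Let $\xi$ be a local parallel section, and consider $(p,z)\mapsto\exp_{h(p)}(z\xi(p))$ for $p\in\widetilde Y$ and small $z$. This map is smooth. It agrees with the holomorphic flow of $\xi$ unless the geodesic segment leaves $Y^\circ$, and for fixed $z$ that only happens on a subset of $Y$ of Hausdorff dimension at most $2d-1$. So the map is holomorphic, takes values in $Y$, and lifts to $Y^\nu$. Hence $\xi$ is a vector field on $Y^\nu$, and it lifts to the functorial resolution. There, $\cE$ defines a regular foliation with Hermitian flat tangent bundle.

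By \cite[Theorem 1.1]{DPPT}, the Zariski closure of a leaf of such a foliation on a compact K\"ahler manifold has a finite \'etale cover which is an equivariant compactification of a connected abelian complex Lie group. In the projective case we may take this group algebraic. The orbits of its linear part are contracted in $M$, so the image of the closure is a flat torus. These tori cover $Y$. \qed

\medskip
We now prepare for Theorem \ref{closing}. The next proposition will be applied twice, first to flat lines and then to formal neighborhoods of tori, so we state it in terms of valuations.

Let $Y\subset M$ be irreducible. Let $K$ be a field with a $\CC$-derivation $\partial$, generated by $\CC(Y)$ and its derivatives. Suppose we are given valuations $\ord_a:K^*\to\mathbb Z$, trivial on $\CC$, with rings $\OO_a$. They are indexed by the points, or {\em places}, of a locally compact Hausdorff space $\cA$ with a Radon measure $\mu$.

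A {\em model} is a smooth projective variety whose function field is a subfield of $K$. A vector bundle on a model, or on $Y$, defines a $K$-vector space with an $\OO_a$-lattice for each $a$. Subspaces and quotients inherit lattices. The {\em degree} of such a space is $\int\ord_a\sigma\,d\mu$, where $\sigma$ generates its determinant. We assume:
\begin{itemize}
\item[(P1)] For $g\in K^*$, the function $\ord g$ is continuous, has compact support and has integral zero. For some $g\in\CC(Y)$ it is not zero almost everywhere.
\item[(P2)] $\partial\OO_a\subset\OO_a$, and $\ord_a\partial g=\ord_ag-1$ whenever $\ord_ag>0$.
\item[(P3)] Every subspace of $TM\otimes K$ has degree at most zero.
\end{itemize}
By (P2), Taylor expansion along $\partial$ embeds $K$ in $\kappa_a((z))$ and preserves orders, where $\kappa_a$ is the residue field. So residues make sense.

On a compact subset of $\cA$, the centers of the places on any given variety take only countably many values outside a null set. Otherwise, discard the centers of positive mass and choose a minimal subvariety carrying some of the remaining mass. By inner regularity, its generic point would have positive mass.

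Let $\Omega=\Omega_{K/\CC}$, and let $\cL$ be the Lie derivative along $\partial$.

\begin{proposition}\label{bott}
Assume {\rm (P1)--(P3)}, and let $Y$ be of general type. Then there are a finite-dimensional $\cL$-stable subspace $S\subset\Omega$, a form $\theta\in\Omega$ with $d\theta\in S\wedge\Omega$, and a continuous, compactly supported function $\nu:\cA\to\mathbb Z$ with $\int\nu\,d\mu>0$, having the following property. At almost every $a$, the element $\theta(\partial)$ has at most a simple pole, with an integer residue that is at least $\nu(a)$.
\end{proposition}

\begin{proof}
Call a space with lattices {\em nef} if all its quotients have non-negative degree. A nef space has a smallest subspace with quotient of degree zero, its {\em positive part}. All non-zero quotients of the positive part have positive degree. Hence it has no non-zero lattice-preserving map to a nef space of degree zero.

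Let $K_j$ be generated by the derivatives of order at most $j$ of $\CC(Y)$. Put $\Omega_j=\Omega_{K_j/\CC}\otimes K$ and $V_j=\Omega_j/\Omega_{j-1}$. Then $\cL$ induces linear surjections $V_j\to V_{j+1}$, so $\dim V_j$ equals a constant $\rho$ for $j\geq j_0\geq1$. For such $j$, if $y\in K_j^\rho$ and $dy$ is a basis of $V_j$, then $K_{j+k}=K_j(\partial y,\dots,\partial^ky)$ is purely transcendental of degree $k\rho$.

Fix a resolution $Y_0\to Y$. The {\em jet lattice} in $\Omega_j$ is spanned by the $d\partial^ig$, with $i\leq j$ and $g$ regular at the center on $Y_0$. By (P3) and the above surjections, it is nef. Call a model of $K_j$ {\em high} if it dominates $Y_0$ and its cotangent lattice contains the jet lattice. High models are cofinal, and their cotangent bundles are nef.

\smallskip
{\em Step 1. For $j\geq j_0$, the lattice induced on $V_j$ by any model of $K_j$ has degree at most zero.}

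We adapt the argument of \cite{Dem}, taking care of the singular locus. We may assume $\rho>0$. After a modification, the lattice comes from a vector bundle $\cV$, filtered with line bundle quotients $L_1,\dots,L_\rho$. Outside a divisor $E$, the modification is an isomorphism, and the sheaf $\OO+\OO\cdot\partial\OO$ is an extension of $\cV$ by $\OO$ via $\partial g\mapsto dg$.

Almost all places centered in $E$ have their centers in a countable set. Let $y_1,\dots,y_\rho$ be ratios of very general hyperplane sections of the original model. Then $y$ is regular and $dy$ is a frame of $\cV$ outside a divisor $D$ containing none of these centers. Blow up $D\cap E$ and resolve, so that $D=G+D'$ and $E=G+E'$ with $D'\cap E'=\emptyset$. Almost no place is centered in $G$, so $\deg G=0$.

Let $U_0$ be the complement of $D'$, and put $u_0=\partial y$. Cover the complement of $E'$ by affine sets $U_\alpha$ on which $\cV$ has a frame, and lift this frame to sections $u_\alpha$ of $\OO+\OO\cdot\partial\OO$ over $U_\alpha\setminus G$. Almost every place has its center in a chart whose $u_\alpha$ is integral at that place.

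Give $u_\alpha^{(i)}=\partial^{i-1}u_\alpha$ the weight $i$. The overlaps of the charts avoid $E'$. On them,
$$u_\alpha^{(i)}=g_{\alpha\beta}u_\beta^{(i)}+(\text{a polynomial of weight at most $i$ in }u_\beta^{(1)},\dots,u_\beta^{(i-1)}),$$
where $g_{\alpha\beta}$ is the cocycle of $\cV$. By induction on $i$, a monomial of weight $w$ with $p$ factors has a coefficient with poles only on $G$, of order at most $c(i-w+p)$, where $c$ is a constant. It follows that the algebras generated by the sheaves $\OO(-2c(2i-1)G)\,u^{(i)}_\alpha$, $i\leq k$, glue. Their part of weight at most $m$ is a vector bundle $\cE_{k,m}$, filtered by the line bundles
$$\sum_{i,l}p_{il}\big(L_l-2c(2i-1)G\big),\qquad p_{il}\geq 0,\quad\sum_{i,l}ip_{il}\leq m .$$

Choose $(p_{il})$ uniformly at random. As $m\to\infty$, the vector $(ip_{il}/m)$ becomes distributed as $(t_{il}/(t_0+\sum t_{il}))$, where the $t$'s are independent exponential variables. Put $m'=m(1+\frac12+\dots+\frac1k)/(k\rho)$. By the law of large numbers, as $m\to\infty$ and then $k\to\infty$,
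$$\frac1{m'}\sum_ip_{il}\to1,\qquad \frac1{m'}\Big(m-\sum_{i,l}ip_{il}\Big)\to0$$
in every $L^q$ with $q<\infty$. Let $A$ be an ample $\mathbb Q$-divisor, and twist by
$$F=4cmG+m'\Big(A-\sum_l(L_l+2cG)\Big),$$
with $m$ sufficiently divisible. The classes of the twisted line bundles, divided by $m'$, tend to $A$ in $L^q$. If $n$ is the dimension of the model, those near $m'A$ have $h^1=0$ and $h^0\geq c'm'^n$. All of them have $h^1$ bounded by a constant times $(1+\|\text{class}\|)^n$. So the sum of $h^0-h^1$ is positive, and $\cE_{k,m}\otimes F$ has a non-zero section.

This section is a non-zero element of $F\otimes K$ that is integral almost everywhere. Hence $\deg F\geq0$, that is, $\deg\cV\leq\deg A$. Now let $A\to0$.

\smallskip
{\em Step 2. The positive part of the cotangent bundle of any high model lies in $\Omega_{j_0}$.}

Call a derivation $D$ of a subfield {\em integral} on a set of places if, for each $g$, we have $Dg\in\OO_a$ at almost all of these places with $g\in\OO_a$. By Step 1 and nefness, all high models induce the jet lattice on $V_j$ almost everywhere, for $j\geq j_0$, and this lattice has degree zero. Divide $\cA$ into finitely many pieces. On each, choose $y$ among the $j_0$-th derivatives of regular functions on $Y_0$ so that $dy$ is a basis of the lattice of $V_{j_0}$. Then $d\partial^iy$ is a basis of the lattice of $V_{j_0+i}$. So for $i\geq1$ the partial derivatives of $K_{j_0+i}$ with respect to the components of $\partial^iy$ are integral.

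We claim that they stay integral when further variables are adjoined. Consider one step $L\subset L(t)$, where $t$ and $\partial/\partial t$ are integral. Extend an integral derivation $D$ of $L$ by $Dt=0$. Let $g=P/Q\in\OO_a$, with $P,Q\in L[t]$ and $P_1P+Q_1Q=1$. If the coefficients of these four polynomials are integral at $a$, then $Q$ is a unit and $Dg\in\OO_a$.

Otherwise some $c\in L$ has $\ord_ac>0$. For $h\in L(t)^*$, differentiating the unit $h^{\ord c}/c^{\ord h}$ gives $\ord_a(\partial h/\partial t)\geq\ord_ah$ almost everywhere. By Taylor's formula, the order of a polynomial is then the least order of its coefficients. So we can scale $P$ and $Q$ to have integral coefficients, with $Q$ a unit. Again $Dg\in\OO_a$, which proves the claim.

Consequently, the lattice induced on $\Omega_k/\Omega_{j_0}$ by a high model has the basis $(d\partial^iy)_{1\leq i\leq k-j_0}$ almost everywhere. Its degree is zero, as required.

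\smallskip
{\em Step 3. The foliation.}

Positive parts increase with the model, so by Step 2 they stabilize at a finite-dimensional space $S$. Choose a high model $Y'$, of dimension $n$, whose positive part is $S$ and such that $S$ is defined over $L=\CC(Y')$. As $K_{Y_0}$ is big, it has positive degree, so $S\neq0$ and $\deg S>0$.

Contraction with $\partial$ is a lattice-preserving map $S\to K$, so it vanishes. Likewise, $\cL$ induces a linear lattice-preserving map from $S$ to $\Omega_{Y''}/S$ for a higher model $Y''$. Hence $\cL S\subset S$.

All models of $L$ above $Y'$ induce lattices of degree zero on $\Omega_{Y'}/S$, so these lattices agree almost everywhere. Divide $\cA$ into finitely many pieces, on each of which the centers lie in an affine chart with regular functions $x_1,\dots,x_r$ whose differentials form a basis of this lattice. The dual derivations $\partial_1,\dots,\partial_r$ of $L$, which annihilate $S$, are then integral, and so are their brackets.

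Therefore the Frobenius map $S\to\Lambda^2(\Omega_{Y'}/S)$ preserves lattices almost everywhere. On each model our degree is given by a movable curve class. For such a class, tensor products of semistable bundles are semistable \cite[Theorem 4.2]{GKP}. So the target has no subspace of positive degree defined over $L$, and the Frobenius map vanishes.

Let $\sigma$ be a rational form on $Y'$ generating $\det S$. We get $d\sigma=\theta\wedge\sigma$ with $d\theta\in S\wedge\Omega$. Put $\nu(a)=\ord_a\sigma$. It remains to find the residues of $\theta(\partial)$, and only a compact set of places needs attention.

\smallskip
{\em Step 4. Formal leaves.}

Work on one of the pieces. Let $\mathcal R_k$ be generated by the $\partial^\beta w$, $|\beta|\leq k$, where $w$ runs through the affine coordinates of the chart. Put $\mathcal R=\bigcup\mathcal R_k$. For almost every $a$ we have $\mathcal R\subset\OO_a$. Let $\pp\subset\mathcal R$ be the center, with residue field $\kappa$, and let
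$$\tau:\mathcal R\to\kappa[[T_1,\dots,T_r]]$$
be Taylor expansion along the commuting derivations $\partial_i$. Since $\partial=\sum(\partial x_i)\partial_i$ on $L$, substituting $T=x(z)-x(0)$ recovers the expansion at $a$. So $\tau$ is injective, and $\ord_ag\geq\ord\tau(g)$.

Restrict to the ray $T=t\xi$, with $\xi$ indeterminate. As $L$ has finite transcendence degree, each series $w(t)$ satisfies a polynomial equation $F(t,w,\delta w,\dots,\delta^pw)=0$, where $\delta=t\,d/dt$. The equation does not depend on $a$. If it is chosen minimal, the last partial derivative of $F$ is non-zero on $w(t)$, because $\tau$ is injective.

We use the classical reduction of such an equation, as in \cite{Mal}. Write $w=w_{\leq l}+t^lW$, with $W=\sum_{j\geq1}W_jt^j$ and $l$ large, and expand $F$ around $w_{\leq l}$. After division by a power of $t$,
\begin{equation}\label{rec}
Q(\delta)W=t\,F_1(t,W,\dots,\delta^pW).
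\end{equation}
Here $Q$ and $F_1$ are polynomials determined by $F$ and $w_{\leq l}$, and $Q(j)\neq0$ for all $j\geq1$. This recursion has two consequences.

First, $\kappa$ is finitely generated, and $\pp$ is the only prime of $\mathcal R$ over $\pp\cap\mathcal R_k$ for large $k$. So, outside a null set, $\pp$ takes countably many values, each on a set of positive measure. Fix one of them.

Second, $W_j$ is a sum over rooted trees with at most $j$ vertices. A vertex of index $i$ contributes a coefficient of $F_1$ and the factor $Q(i)^{-1}$, up to an integer. The indices of its children add up to less than $i$, so at most $j/i$ vertices have index $i$. Consider the coefficients of order less than $k$ of all monomials of degree at most $k$ in the series $w(t)$. They have as a common denominator the product, over all $w$, of $\prod_{i\leq k}Q(i)^{\lfloor k/i\rfloor}$. Their numerators are polynomials of degree $O(k\log k)$ in a fixed finite set of elements.

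\smallskip
{\em Step 5. The residues.}

Regard the $\CC$-derivations of $\kappa$, and the $\partial_i$, as derivations $\mathcal R\to\kappa$. Let $n'$ be the dimension of their span. We claim that $n'\geq n$.

Say that $\partial_1,\dots,\partial_q$ form a basis modulo the derivations of $\kappa$. If $q=0$, then $\pp\subset\ker\tau=0$ and the claim is clear. Otherwise, on $\pp$ each $\partial_i$ is a $\kappa$-linear combination of $\partial_1,\dots,\partial_q$. By induction on the order, setting $T_{q+1}=\dots=T_r=0$ does not change $\ord\tau(g)$. So we can repeat Step 4 with $\xi=(1,\xi_2,\dots,\xi_q,0,\dots,0)$. The coefficients now lie in a field of transcendence degree $n'-1$.

The polynomials of degree at most $m$ on the chart form a space of dimension at least $cm^n$. For $k\geq m$, the requirement $\ord\tau(g)\geq k$ imposes $O(k(k\log k)^{n'-1})$ linear conditions over $\CC$. If $n'<n$, there are non-zero solutions with $k/m\to\infty$. Such a $g$ has order at least $k$ on a fixed set of positive measure, while the negative part of $\ord g$ has integral $O(m)$. This contradicts (P1) and proves the claim.

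Choose derivations $\delta_1,\dots,\delta_{n-r}$ of $\kappa$ that are independent modulo the $\partial_i$. Let them act on coefficients, and put $\tilde\delta_jg=(\delta_j\tau g)(x(z)-x(0))$. These are derivations $\mathcal R\to\kappa_a[[z]]$. They are independent modulo the $\partial_i$, since this holds at $z=0$. So
$$\Delta(z)=\sigma(\tilde\delta_1,\dots,\tilde\delta_{n-r})$$
is non-zero and has order at least $\ord_a\sigma$. The $\delta_j$ commute with the $\partial/\partial T_i$, and the Lie derivative of $\sigma$ along $\partial_i$ is $\theta(\partial_i)\sigma$. Hence $\theta(\partial)=\Delta'/\Delta$, which finishes the proof.
\end{proof}

In both applications, Proposition \ref{bott} will contradict a residue theorem.

\begin{lemma}\label{recurrent}
Suppose that all members of a non-empty, compact, translation invariant family of entire curves in $M$ have the same Zariski closure $Y$. Then $Y$ is a flat torus.
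\end{lemma}

\begin{proof}
Take all lifts of the curves to the cover $A\times N$ of Theorem \ref{split}, and project them to the image of $\{0\}\times N$. If $\dim N>0$, we obtain a family of the same kind. So it suffices to reach a contradiction when $Y$ is of general type. We may take the family minimal. Its members have bounded derivative, so they are flat lines up to scaling. Fix a member $\ell$, and let $K$ be generated by $\ell^*\CC(Y)$ under $\partial=d/dz$.

Each $g\in K^*$ is a quotient of two jet differentials, with values in a line bundle, evaluated on $\ell$. By minimality, these vanish identically on no member of the family. By compactness, they have a bounded number of zeros in each unit disc and are bounded below outside the $\epsilon$-neighborhood of their zeros. Also, $\log|g|$ is bounded in $L^1$ on unit discs.

Let $\chi\geq0$ be a bump function, and put $\chi_r(z)=\chi(z/r)$. Define the density of $E\subset\CC$ as the limit of $r^{-2}\sum_{a\in E}\chi_r(a)$ along a fixed ultrafilter as $r\to\infty$. Let $\cA$ be the space of ultrafilters on $\CC$ that contain the set of zeros and poles of some $g\in K^*$. Orders of vanishing extend continuously to $\cA$, and density defines a Radon measure. Property (P2) is clear. The Poincar\'e--Lelong formula, tested against $\chi_r$, gives (P1), and it gives (P3) because $\ell^*TM$ is semi-negative.

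Apply Proposition \ref{bott}, and write $g=\theta(\partial)$ as a quotient whose denominator vanishes on the support of $\nu$. For small $\epsilon$, the components of the $\epsilon$-neighborhood of the zeros of the denominator have bounded diameter and perimeter, and $g$ is bounded outside them. So the total residue of $g$ in each component is bounded. By Stokes' theorem for $\chi_rg\,dz$, the sum of these total residues, weighted by $\chi_r$, is $O(r)$.

On the other hand, the conclusion of Proposition \ref{bott} is an open condition on $a$, so it fails only at a set of points of density zero. The same sum, divided by $r^2$, therefore has limit at least $\int\nu\,d\mu>0$. This is a contradiction.
\end{proof}

\begin{lemma}\label{formal}
Let $B=\CC^g/\Lambda$ be an abelian variety, and let $\Lambda$ act on the $\CC$-algebra $\CC[[t]]=\CC[[t_1,\dots,t_d]]$. Let $\Phi:\CC^g\times\Spf\CC[[t]]\to M$ be a $\Lambda$-invariant formal holomorphic map that is not constant on $t=0$. Then the Zariski closure $Y$ of its image is not of general type.
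\end{lemma}

\begin{proof}
Put $t^{(0)}=t$, and introduce formal variables $t_i^{(j)},z_i^{(j)}$ for $j\geq1$. Each series below involves finitely many of them. Choose a dense vector $v$, and put
$$\partial=\partial_v+\sum z_i^{(1)}\frac{\partial}{\partial z_i}+\sum z_i^{(j+1)}\frac{\partial}{\partial z_i^{(j)}}+\sum t_i^{(j+1)}\frac{\partial}{\partial t_i^{(j)}} .$$
Extend the action of $\Lambda$ so that it commutes with $\partial$. It then fixes the differential field $K$ generated by $\Phi^*\CC(Y)$.

We may assume that the linear part of $\gamma t_i$ involves only the $t_l$ with $l\geq i$, for all $\gamma\in\Lambda$. Give the formal variables rationally independent weights in $[1,2)$, increasing with $i$ and with $j$. Then $\gamma$ multiplies each variable by a character times a factor $1+(\text{terms of positive weight})$. Let $\lc$ denote the coefficient of the monomial of least weight. For $f\in K^*$, the meromorphic function $\lc(f)$ on $\CC^g$ has constant multipliers, so its divisor on $B$ is numerically trivial.

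Fix a polarization of $B$. For a prime divisor $D\subset B$, let $\OO_D$ be the ring of meromorphic functions on $\CC^g$ without pole along a chosen component of its preimage. Power series over $\OO_D$ form a unique factorization domain. As places we take the pairs $(D,q)$, where $q$ is a prime of this domain with $\ord_D\lc(q)>0$. We give such a place the mass $\deg D\cdot\ord_D\lc(q)$.

Each $f\in K^*$ is a quotient of series with entire coefficients that $\Lambda$ multiplies by units. So $\ord f$ has finite support, and its integral is the degree of the divisor of $\lc(f)$, which is zero. Similarly, $\OO(1)$ has positive degree. This is (P1).

Since $v$ is not tangent to $D$, we have $\lc(\partial q)=\partial_v\lc(q)$, which vanishes on $D$ to lower order than $\lc(q)$. So $q\nmid\partial q$, which gives (P2).

For $0\neq\sigma\in\Lambda^pTM\otimes K$, the integral of $\ord\sigma$ is at most the degree of the divisor of $\lc(\sigma)$. The latter is a meromorphic section of a semi-negative bundle on $B$, twisted by a flat line bundle. This gives (P3).

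Suppose that $Y$ is of general type, and apply Proposition \ref{bott}. Regard the elements of $\Omega$ as forms in $z$ and the formal variables. On non-zero such forms, $\cL$ raises the highest order $j$ of a differential that occurs. So $S$ maps to zero, and $\theta$ becomes a {\em closed} invariant form.

Let $n_q$ be the residue of $\theta(\partial)$ at $q$, and put $\theta'=\theta-n_q\,dq/q$. Then $\cL\theta'=d(\theta'(\partial))$ has no pole along $q$. As $\cL$ raises pole orders, $\theta'$ has none either.

Expand $\theta$ in Laurent monomials of increasing weight, with coefficients meromorphic on $\CC^g$. Denote the formal variables by $s_i$. By Euler's formula, a closed form of non-zero weight is exact. Thus
$$\theta=\theta_0+\sum r_i\,\frac{ds_i}{s_i}+d\Psi,$$
where $r_i\in\CC$ and $\theta_0$ is a closed meromorphic form on $\CC^g$. By the last paragraph, $\theta_0$ has only logarithmic poles, with residue $\sum_qn_q\ord_D\lc(q)$ over $D$. So $\theta_0=dF/F$, where the divisor of $F$ descends to $B$ and has degree at least $\int\nu\,d\mu>0$.

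Write $\gamma s_i=\chi_i(\gamma)s_iU_{\gamma,i}$, where $U_{\gamma,i}-1$ has positive weight. Then
$$c_\gamma=\gamma\Psi-\Psi+\sum r_i\log U_{\gamma,i}$$
is an additive cocycle. The invariance of $\theta$ gives $dc_\gamma=\theta_0-\gamma\theta_0$. So $c_\gamma$ is an entire function of $z$ alone, and $\gamma F/F$ is $e^{-c_\gamma}$ times a character. Hence the divisor of $F$ has zero Chern class, a contradiction.
\end{proof}

We now turn Lemma \ref{formal} into a positivity statement. An immersion of a compact space into $X$ extends to a local isomorphism $U\to X$, where $U$ contains the given space as a closed subspace. We form $U$ inside the corresponding neighborhood over $M$, so that it carries the metric and the bundle $TM$.

Let $O\subset U$ be an abelian variety, with ideal $I$. A coherent sheaf $\cF$ is {\em nef} along $O$ if $\OO(1)$ is nef on $\mathbb P(\cF|_O)$. It is {\em homogeneous} along $O$ if each $\cF/I^k\cF$ is a successive extension of line bundles in $\Pic^0(O)$. The sheaf $I$ is nef, since $I/I^2$ is a quotient of the conormal bundle in $M$, which is a direct summand of $\Omega_M|_O$. So $I^k\cF$ is nef whenever $\cF$ is.

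\begin{lemma}\label{homog}
{\rm (1)} A map from a nef sheaf to a successive extension of line bundles in $\Pic^0(O)$ has nef kernel. Its image and cokernel are again such extensions.

{\rm (2)} The kernel of a surjection from a nef sheaf to a homogeneous sheaf is nef. Extensions of homogeneous sheaves are homogeneous.
\end{lemma}

\begin{proof}
(1) By induction, it is enough to treat a map $\cF\to L$ with $L\in\Pic^0(O)$. Restriction to curves shows that it is zero or onto, and that the kernel of $\cF|_O\to L$ is nef. The kernel of $\cF\to L$ is an extension of that sheaf by $I\cF$.

(2) If $\mathcal K$ is the kernel, then $\mathcal K+I^k\cF$ is nef by (1). It surjects onto $\mathcal K|_O$ for large $k$, by the Artin--Rees lemma. For an extension $0\to\cF'\to\cF\to\cF''\to0$, the sheaf $\cF'\cap I^k\cF=\ker(I^k\cF\to I^k\cF'')$ is therefore nef. Apply (1) to its map to $\cF'/I^k\cF'$.
\end{proof}

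Given an immersion $e:B\to X$, let $P=B\times N\subset U$ be as in Lemma \ref{tori}. We call the tori $B\times\{y\}$ {\em orbits}. Let $P_1$ be the union of the irreducible components of $P$ containing $B\times\{e\}$, and let $P_2$ be the union of the others. Their ideals are nef along all orbits, by Lemma \ref{homog}.

\begin{proposition}\label{ideal}
After replacing $B$ by a finite cover, there is a coherent ideal $J\subset\OO_U$ with zero set $P$ such that, for each orbit $O\subset P_1$, the sheaf $J|_O$ is nef and has no quotient in $\Pic^0(O)$.
\end{proposition}

\begin{proof}
Let $O=B\times\{y\}$ be an orbit, with ideal $I$. By Lemma \ref{homog}, there is a smallest ideal $I_k\supset I^k$ with $\OO_U/I_k$ homogeneous, and $I_k=I_{k+1}+I^k$. These ideals define a formal subspace $W$ along $O$, which contains the completion of $P$. By uniqueness, $W$ is compatible with finite covers of $B$. Call $y$ {\em complete} if some power of $I_P$ vanishes on $W$. This can be tested in the ring $\mathcal R=\widehat\OO_{W,(0,y)}$, because the sheaves $\OO_U/I_k$ have no embedded components. Completeness persists under finite covers of $B$, and the germ of $P$ at a complete point does not change.

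\smallskip
{\em Step 1. Each $y$ becomes complete after a finite cover of $B$.}

Let $\mathcal R_k$ be the structure sheaf of the $k$-th infinitesimal neighborhood of the diagonal in $O\times W$, viewed as an algebra over the first factor. The sheaves $I^j\OO_W/I^{j+1}\OO_W$ are homogeneous vector bundles. So $W$ is normally flat along $O$, and $\mathcal R_k$ is filtered by their bundles of $(k-j)$-jets. Thus $\mathcal R_k$ is homogeneous.

Homogeneous bundles on an abelian variety have canonical flat connections, compatible with all morphisms and with tensor products (see \cite[Section 3]{Sim}). Applying this to the algebras $\mathcal R_k$, we obtain an action of the lattice $\Lambda$ of $B$ on $\mathcal R$ and an invariant map $\CC^g\times\Spf\mathcal R\to X$. On $\{0\}\times\Spf\mathcal R$, this map is the inclusion.

Let $\pp$ be a minimal prime of $\mathcal R$. We pass freely to subgroups of finite index in $\Lambda$. Then $\Lambda$ acts on the functorial resolution of $\operatorname{Spec}\mathcal R/\pp$ \cite{Tem}. It acts linearly on the projective closed fiber, so it has a fixed point by Borel's theorem. Completing there, we get an equivariant injection $\mathcal R/\pp\to\CC[[t]]$, and a map $\Phi$ as in Lemma \ref{formal}.

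Let $A\times N'$ be the cover given by Theorem \ref{split} for the Zariski closure of $\Phi$. The source of $\Phi$ is normal, so $\Phi$ lifts to $A\times N'$, invariantly under a subgroup of finite index. Its projection to the image of $\{0\}\times N'$ is Zariski dense, hence constant on $t=0$ by Lemma \ref{formal}. So on $t=0$ the lift is a translate of a homomorphism $B\to A$.

The resulting action of $B$ defines a morphism $A\times N'\to\Hom(B,X)$ that sends $\Phi(0,0)$ to $y$. Hence $\Phi(0,\cdot)$ factors through the germ of $P$, that is, $I_P\mathcal R\subset\pp$. One cover of $B$ works for all $\pp$, so $y$ is complete.

\smallskip
{\em Step 2. Construction of $J$.}

Let $\cF$ be a coherent sheaf on $B\times N$ that is nef on all orbits. The top cohomology sheaf $\mathcal G$ of its relative Fourier--Mukai transform \cite{Muk} commutes with base change. Its fiber at $(L,y)$ is dual to $\Hom(\cF_y,L^{-1})$. As $\cF_y$ surjects onto the sum of its distinct quotients in $\Pic^0$, the support of $\mathcal G$ is finite over $N$.

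So the inverse transform of $\mathcal G[-g]$ is a sheaf $\cQ(\cF)$, homogeneous along all orbits, with a natural map $\cF\to\cQ(\cF)$. Over each Artinian subscheme of $N$, homogeneous sheaves correspond to sheaves of finite length, so this is the universal map to a homogeneous sheaf. It is onto by Lemma \ref{homog}.

Put $J_1=I_P$ and $J_{i+1}=\ker(J_i\to\cQ(J_i|_P))$. Then $J_i\supset I_P^i$. By Lemma \ref{homog}, $J_i$ is nef and $\OO_U/J_i$ is homogeneous along each orbit. The latter fact and the universal property give, by induction on $i$,
$$I_k\subset J_i+I^k,\qquad J_i\subset I_k+I_P^i .$$
If $I_P^i$ vanishes on $W$, it follows that $J_i=J_{i+1}$ near $O$. Then $J_i|_O$ has no quotient in $\Pic^0(O)$. Conversely, if $J_i=J_{i+1}$ near $O$, then $J_i$ maps to zero in each $\OO_U/I_k$, so $y$ is complete. In particular, completeness is an open condition.

First make $e$ complete. Further covers of $B$ do not change the components of $\Hom(B,X)_{\rm red}$ through $e$. By Step 1, openness and compactness, one such cover makes all their points complete. Then $J=J_i$ works for large $i$.
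\end{proof}

In the next lemma, norms are measured on a finite system of local generators.

\begin{lemma}\label{functional}
Let $\cE$ be a nef coherent sheaf on $B$. Let $\ell(z)=b+zv$, and let $\lambda:\ell^*\cE\to\OO_\CC$ be a non-zero morphism. Then $|\lambda|$ is not $O(e^{-c|z|^2})$ for any $c>0$. If $v$ is dense and $\lambda$ is bounded, then $\cE$ has a quotient in $\Pic^0(B)$.
\end{lemma}

\begin{proof}
Let $A$ be ample on $B$. For each $p\geq1$, a power of $\OO(p)\otimes A$ is base point free on $\mathbb P(\cE)$. If $|\lambda|=O(e^{-c|z|^2})$, its sections give sections of $\ell^*A^k$ of norm $O(e^{-ckp|z|^2})$. For large $p$ these vanish by the maximum principle, so $\lambda=0$.

Now let $v$ be dense and $\lambda$ bounded. Then $\lambda$ defines an entire curve in $\mathbb P(\cE)$ whose Nevanlinna characteristic with respect to $\OO(1)$ is bounded above. Let $\pi:Y\to B$ be a resolution of its Zariski closure. It is surjective, say of relative dimension $d$. Let $\beta$ be a constant semi-positive $(1,1)$-form on $B$ with kernel $\CC v$.

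The nef class $\OO(1)+\pi^*\beta$ also has characteristic bounded above. By Jensen's formula, it contains no K\"ahler current with analytic singularities. So its top self-intersection is zero \cite[Theorem 2.12]{DP}, and thus $\OO(1)^{d+1}\cdot\pi^*\beta^{g-1}=0$. The class $\pi_*(\OO(1)^{d+1})$ is rational and semi-positive, and it vanishes on $v$. As $v$ is dense, this class is zero.

Hence $\cE$ modulo torsion is not ample on a general complete intersection curve. By \cite{Har} and \cite{MR}, $\cE$ has a non-zero torsion-free quotient of degree at most zero. On a modification of $B$, this quotient becomes a nef bundle with numerically trivial determinant. Such a bundle has a non-zero unitary flat quotient \cite{DPS}. As the fundamental group is $\Lambda$, we obtain a quotient of $\cE$ in $\Pic^0(B)$.
\end{proof}

We come to the analysis of large discs. Fix $e$, $U$ and $J$ as in Proposition \ref{ideal}. For an ideal $I$, let $\varphi_I=\log|I|\leq0$ be the quasi-plurisubharmonic function obtained by gluing local generators, as in \cite{DP}. For a subvariety we use its reduced ideal. We extend the fields $\xi_v$ to $U$, linearly in $v$, by gluing local holomorphic extensions. From now on, limits in $n$ are taken along a free ultrafilter.

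Let $T_n\to\infty$. Let $f_n$ be holomorphic maps to $U$, defined on any given compact subset of a plane domain for large $n$, with $|f_n'|^2/T_n$ locally bounded. The functions $\varphi_I\circ f_n/T_n$ have Laplacian locally bounded below. So they converge in $L^1_{\rm loc}$ to an upper semi-continuous function $u_I\leq0$, or locally uniformly to $u_I=-\infty$. We call $(f_n)$ {\em tangential} if, whenever $z_n$ converges in the domain, $f_n'(z_n)/\sqrt{T_n}$ tends to some $\xi_v(p)$ with $p\in P_1$.

\begin{lemma}\label{limits}
{\rm (1)} If $(f_n)$ is tangential, then $u_J$, $u_{P_1}$ and $u_{P_2}$ are subharmonic or $-\infty$. If moreover all sequences $z_n\to z_0$ give the same dense vector $v$, then $u_J$ is not a finite constant near $z_0$.

{\rm (2)} Suppose that $u_{P_1}$ is negative and subharmonic, or $-\infty$, on $D(1)$. Suppose that the maps to $X$ extend to a larger disc with $|f_n'|^2=O(T_n)$. Then for some $\eta,c>0$ they lift to $U$ on $D(1+\eta)$, with $\varphi_{P_1}\circ f_n\leq-cT_n$.

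{\rm (3)} Suppose that $u_{P_1}<0$. On each relatively compact disc, $f_n'=\xi_{b_n}+\sigma_n$, where $b_n$ is a holomorphic map to $\Lie B$,
$$\langle\sigma_n,\xi_v\rangle=O(e^{-cT_n})\quad\text{for each }v,\qquad \Delta\log(1+|\sigma_n|^2)\geq-o(1).$$
\end{lemma}

\begin{proof}
(1) Let $q$ be a real quadratic polynomial with $\Delta q=4c$ such that $u_I-q$ has a strict, finite local maximum at $z_0$. By Hartogs' lemma, $\varphi_I\circ f_n-T_nq$ has local maxima at points $z_n\to z_0$. The maps $F_n(\zeta)=f_n(z_n+\zeta/\sqrt{T_n})$ converge to a totally geodesic map, hence to a line $\ell$ in an orbit $O\subset P_1$. For suitable holomorphic polynomials $h_n$,
$$\varphi_I(F_n(\zeta))-\operatorname{Re}h_n(\zeta)\leq c|\zeta|^2,$$
with equality at $0$. So the maps $s\mapsto e^{-h_n}\,s\circ F_n$, for $s\in I$, converge to a morphism $\lambda:\ell^*(I|_O)\to\OO_\CC$ with $|\lambda(0)|=1$ and $|\lambda|\leq e^{c|\zeta|^2}$.

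For our three ideals, Lemma \ref{functional} gives $c\geq0$. This means that $u_I$ is subharmonic. If $u_J$ is constant near $z_0$, take $q=c|z-z_0|^2$ and let $c\downarrow0$. By compactness of $P_1$, we get a bounded non-zero $\lambda$ along a line of direction $v$. This contradicts Lemma \ref{functional} and Proposition \ref{ideal}.

(2) Write $\varphi=\varphi_{P_1}$. After shrinking $U$, the set $\{\varphi\leq-k\}$ is compact for some $k$. By the maximum principle, $u_{P_1}\leq-c(1-|z|)$ for some $c>0$. So for small $\eta$ and large $n$ we have $(\varphi\circ f_n+k)/T_n\leq-c\eta/2$ on $D(1-\eta)$.

Let $\rho\leq1+2\eta$ be the largest radius up to which the lift exists in $\{\varphi\leq-k\}$. On the annulus $1-\eta\leq|z|\leq\rho$, the maximum principle gives
$$(\varphi\circ f_n+k)/T_n\leq-\tfrac c{12}(\rho-|z|)-C(\rho-|z|)^2,$$
provided that $C$ is large and then $\eta$ is small, independently of $n$. If $\rho<1+2\eta$, then $\varphi\circ f_n=-k$ at some point of the outer circle. The gradient there is at least $cT_n/12$, but it is also $O(\sqrt{T_n})$. So $\rho=1+2\eta$, and the inequality gives the claim.

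(3) Call a quantity negligible if it is $O(e^{-cT_n})$ for some $c>0$. By Cauchy's estimates, local generators of $I_P$ are negligible along $f_n$, and so are their derivatives of any fixed order. By the \L ojasiewicz inequality, $f_n'$ is at negligible distance from a Zariski tangent vector of $P$. By \eqref{null}, $\partial_{\bar z}\langle f_n',\xi_v\rangle$ is negligible. The Cauchy transform now corrects the component of $f_n'$ in $\Lie B$ to a holomorphic map $b_n$, with negligible error.

Locally, $\sigma_n$ differs negligibly in $C^2$ from a holomorphic section of $f_n^*TM$. By \eqref{null} again, $R(f_n',\overline{f_n'},\sigma_n,\overline\sigma_n)$ differs negligibly from $R(\sigma_n,\overline\sigma_n,\sigma_n,\overline\sigma_n)\leq0$. Bochner's formula gives the last inequality.
\end{proof}

\begin{proposition}\label{gauss}
Let $v\in\Lie B$ be a dense unit vector. There is $\delta>0$ with the following property. Let $r\geq1/\delta$, and let $f:D(r)\to X$ be holomorphic, with $|f'|\leq1+\delta$ and with $f'(0)$ within $\delta$ of $de_0(v)$ in $TM$. Then the lift of $f$ to $U$ that starts near $(0,e)$ exists on $D(r/4)$, and there
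$$\varphi_{P_1}\circ f\leq-\delta r^2 .$$
\end{proposition}

\begin{proof}
Suppose that $f_n:D(r_n)\to X$ are counterexamples for $\delta_n\to0$. They converge to the line $e(zv)$. So there are $\eta_n\to0$, with $\eta_n\geq2\delta_n$, such that on $D(1/\eta_n)$ the lift exists and $f_n'$ is within $\eta_n$ of the set $\xi_v(P_1)$. Let $\rho_n\leq r_n/2$ be the largest radius up to which the lift exists with $f_n'$ within $\eta_n^{1/3}$ of this set. The maps $f_n(\rho_nz)$ are tangential on $D(1)$, with $T_n=\rho_n^2$.

We claim that $u_J\not\equiv0$. Let $m_n(s)$ be the mean of $-\varphi_J\circ f_n$ on the circle of radius $s$. It tends to infinity for bounded $s$. If $u_J\equiv0$, then $m_n(t\rho_n)=o(\rho_n^2)$ for each $t\in(0,1)$. So there are $s_n\to\infty$ with $s_n=o(\rho_n)$ and $m_n(s_n)=s_n^2$. The maps $f_n(s_nz)$ are tangential on $\CC$. Their function $u_J$ is subharmonic, non-positive and not $-\infty$, hence a finite constant. This contradicts Lemma \ref{limits}(1) and proves the claim.

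Thus $u_J<0$ on $D(1)$. Since $(0,e)\notin P_2$, we have $u_{P_2}(0)=0$, so $u_{P_2}\equiv0$. A power of $I_{P_1}I_{P_2}$ lies in $J$, so $u_{P_1}<0$. By Lemma \ref{limits}(2), the lift extends to $D((1+\eta)\rho_n)$, with $\varphi_{P_1}\circ f_n\leq-c\rho_n^2$.

By Lemma \ref{limits}(3), on a slightly smaller disc $\langle f_n',\xi_v\rangle$ is within $O(\eta_n)$ of a holomorphic function. That function is bounded by $1+O(\eta_n)$ and equals $1+O(\eta_n)$ at $0$. Harnack's inequality gives $|f_n'-\xi_v|^2=O(\eta_n)$ on the closure of $D(\rho_n)$. By maximality, $\rho_n=r_n/2$. So $f_n$ is not a counterexample for large $n$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{closing}.}
Let $\ell$ be a flat line in $X$. The closure of the set of its translates contains a minimal compact invariant set, whose members all have the same Zariski closure. By Lemma \ref{recurrent}, one of them has the form $e(zv)$, where $e:B\to X$ is an immersion and $v$ is dense.

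Apply Proposition \ref{gauss} to translates of $\ell$ converging to this line, and let $r\to\infty$. We obtain lifts of $\ell$ to $P_1$ on which $\langle\ell',\xi_v\rangle$ takes values arbitrarily close to $1$. This function is constant on each lift by \eqref{null}, and there are only finitely many lifts. So one lift has $\ell'=\xi_v$, and $\ell$ is Zariski dense in the image of an orbit.

We now know that every flat line has the form $e(zv)$ with $v$ dense. By Proposition \ref{gauss} with $r\to\infty$, all nearby flat lines lie in the image of the corresponding $P_1$. The set of flat lines in $X$ is compact, so finitely many such images contain them all. Each image is a closed subvariety and a union of flat tori. Hence their union is $Z(X)$. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{main}.}
Let $\varphi=\varphi_{Z(X)}\leq0$ on $M$, with $\varphi=0$ if $Z(X)$ is empty. By the \L ojasiewicz inequality, it suffices to find $n$ with $|f'(0)|^2\leq n(n-\varphi(f(0)))$ for all $f$. Suppose that there is no such $n$.

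Apply Brody's reparametrization to the continuous function $|f'|/(n-\varphi\circ f)^{1/2}$. This gives maps $f_n$ to $X$, on discs exhausting $\CC$, with
$$|f_n'|^2\leq4(n-\varphi\circ f_n),\qquad |f_n'(0)|^2=n-\varphi(f_n(0))=:T_n<\infty .$$
The positive functions $h_n=(n-\varphi\circ f_n)/T_n$ satisfy $h_n(0)=1$ and $\Delta h_n\leq Ch_n$. By the Jensen and Gronwall inequalities, their circle means are locally bounded. As $|f_n'|^2$ is subharmonic, $|f_n'|^2/T_n$ is locally bounded. So $\log(|f_n'|/\sqrt{T_n})$ converges in $L^1_{\rm loc}$ to a subharmonic function $\log\lambda\not\equiv-\infty$.

We first find a family of tori that the $f_n$ follow. Push Lebesgue measure on $D(1)$ forward to $\CC\times TM$ by $z\mapsto(z,f_n'(z)/\sqrt{T_n})$, and take the limit. The limit is carried by pairs $(z,w)$ such that $|w|=\lambda(z)>0$ and $w$ is tangent to a flat line in $X$. By Theorem \ref{closing}, $w=de_0(v)$, where $e:B\to X$ is an immersion and $v$ is dense.

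There are only countably many spaces $\Hom(B,X)$. So the limit measure lifts to a Borel measure on the set of such triples $(z,e,v)$. Choose a triple $(z_0,e,v)$ in its support, and apply Propositions \ref{ideal} and \ref{gauss} to $e$ and $v/|v|$. Let $\mathcal K$ be a compact set of triples, of positive measure, in a very small neighborhood of the chosen one. There are sets $E_n$ near $z_0$, of area bounded below, on which $(z,f_n'(z)/\sqrt{T_n})$ is within $o(1)$ of the image of $\mathcal K$.

By upper semi-continuity and Hartogs' lemma, $|f_n'|\leq(1+\delta)\lambda(z_0)\sqrt{T_n}$ on a fixed disc around $z_0$. So Proposition \ref{gauss} applies at each point of $E_n$. Each such point gives a lift of $f_n$ to $U$, on a fixed smaller disc around $z_0$, with $\varphi_{P_1}\circ f_n\leq-cT_n$. The number of such lifts is bounded. After shrinking $E_n$, while keeping its area bounded below, we may assume that all its points give the same lift.

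Let $D$ be the largest open disc around $z_0$ such that, on each of its compact subsets, these lifts extend with $\varphi_{P_1}\circ f_n\leq-cT_n$ for some $c>0$. Write $f_n'=\xi_{b_n}+\sigma_n$ as in Lemma \ref{limits}(3). The functions $\log((1+|\sigma_n|^2)/T_n)$ are locally bounded above and subharmonic up to $o(1)$, and they tend to $-\infty$ on $E_n$. Hence they tend to $-\infty$ locally uniformly. So $(f_n)$ is tangential on $D$, and $u_{P_1}$ is subharmonic or $-\infty$ there. Lemma \ref{limits}(2) now shows that $D=\CC$.

By Lemma \ref{limits}(1), the non-positive function $u_J$ on $\CC$ is constant or $-\infty$. The maps $b_n/\sqrt{T_n}$ converge locally uniformly. At a limit point of the $E_n$, their limit is the vector of a triple in $\mathcal K$, so it is dense. Lemma \ref{limits}(1) therefore forces $u_J=-\infty$.

A power of $I_P$ lies in $J$, and $P$ maps into $Z(X)$. It follows that $\varphi(f_n(0))/T_n\to-\infty$. But $\varphi(f_n(0))\geq-T_n$ by the definition of $T_n$. This contradiction proves the estimate.

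The estimate bounds the Kobayashi pseudometric from below by a continuous metric that is positive outside $Z(X)$. This gives the remaining assertions. \qed

\begin{remark}
A compact K\"ahler manifold of general type is projective, so the Green--Griffiths--Lang conjecture holds for all compact K\"ahler manifolds with $H\leq0$. The K\"ahler symmetries enter in an essential way, through \eqref{null} and the semi-negativity of $TM$ along flat lines. Our proof does not cover Hermitian metrics.
\end{remark}

\begin{thebibliography}{QWWZ}

\bibitem[BDET]{BDET} F. Bei, S. Diverio, P. Eyssidieux, S. Trapani, {\em Weakly K\"ahler hyperbolic manifolds and the Green--Griffiths--Lang conjecture}, arXiv:2204.04096.

\bibitem[BCHM]{BCHM} C. Birkar, P. Cascini, C. Hacon, J. McKernan, {\em Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010).

\bibitem[Dem]{Dem} J.-P. Demailly, {\em Holomorphic Morse inequalities and the Green--Griffiths--Lang conjecture}, Pure Appl. Math. Q. 7 (2011).

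\bibitem[DP]{DP} J.-P. Demailly, M. P\u aun, {\em Numerical characterization of the K\"ahler cone of a compact K\"ahler manifold}, Ann. of Math. 159 (2004).

\bibitem[DPS]{DPS} J.-P. Demailly, T. Peternell, M. Schneider, {\em Compact complex manifolds with numerically effective tangent bundles}, J. Algebraic Geom. 3 (1994).

\bibitem[DT]{DT} S. Diverio, S. Trapani, {\em Quasi-negative holomorphic sectional curvature and positivity of the canonical bundle}, J. Differential Geom. 111 (2019).

\bibitem[DPPT]{DPPT} S. Druel, J. V. Pereira, B. Pym, F. Touzet, {\em Numerically flat foliations on K\"ahler manifolds}, arXiv preprint, 2024.

\bibitem[GKP]{GKP} D. Greb, S. Kebekus, T. Peternell, {\em Movable curves and semistable sheaves}, Int. Math. Res. Not. (2016).

\bibitem[Gue]{Gue} H. Guenancia, {\em Quasiprojective manifolds with negative holomorphic sectional curvature}, Duke Math. J. 171 (2022).

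\bibitem[GHX]{GHX} B. Guo, L. Hou, S.-Y. Xie, {\em Entire curves on surfaces of log general type}, arXiv:2612.24584.

\bibitem[Har]{Har} R. Hartshorne, {\em Ample vector bundles on curves}, Nagoya Math. J. 43 (1971).

\bibitem[HLWZ]{HLWZ} G. Heier, S. S. Y. Lu, B. Wong, F. Zheng, {\em Reduction of manifolds with semi-negative holomorphic sectional curvature}, Math. Ann. 372 (2018).

\bibitem[Kaw]{Kaw} Y. Kawamata, {\em On Bloch's conjecture}, Invent. Math. 57 (1980).

\bibitem[Kob]{Kob} S. Kobayashi, {\em Complex manifolds with nonpositive holomorphic sectional curvature and hyperbolicity}, T\^ohoku Math. J. 30 (1978).

\bibitem[Mal]{Mal} B. Malgrange, {\em Sur le th\'eor\`eme de Maillet}, Asymptotic Anal. 2 (1989).

\bibitem[McQ]{McQ} M. McQuillan, {\em Diophantine approximations and foliations}, Publ. Math. IH\'ES 87 (1998).

\bibitem[MR]{MR} V. Mehta, A. Ramanathan, {\em Semistable sheaves on projective varieties and their restriction to curves}, Math. Ann. 258 (1982).

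\bibitem[Muk]{Muk} S. Mukai, {\em Fourier functor and its application to the moduli of bundles on an abelian variety}, Adv. Stud. Pure Math. 10 (1987).

\bibitem[NPC]{NPC} {\em Nonpositive curvature and hyperbolicity on compact K\"ahler manifolds}, arXiv:2612.46450.

\bibitem[Och]{Och} T. Ochiai, {\em On holomorphic curves in algebraic varieties with ample irregularity}, Invent. Math. 43 (1977).

\bibitem[OAI]{OAI} OpenAI, {\em Log abundance in characteristic zero}, preprint, 2026.

\bibitem[QWWZ]{QWWZ} C. Qing, W. Wang, X. Wang, X. Zhou, {\em Compact K\"ahler manifolds with semi-negative holomorphic sectional curvature}, arXiv:2612.42717.

\bibitem[Sim]{Sim} C. Simpson, {\em Higgs bundles and local systems}, Publ. Math. IH\'ES 75 (1992).

\bibitem[Tem]{Tem} M. Temkin, {\em Functorial desingularization of quasi-excellent schemes in characteristic zero: the nonembedded case}, Duke Math. J. 161 (2012).

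\bibitem[WY]{WY} D. Wu, S.-T. Yau, {\em Negative holomorphic curvature and positive canonical bundle}, Invent. Math. 204 (2016).

\bibitem[Yam]{Yam} K. Yamanoi, {\em Pseudo Kobayashi hyperbolicity of subvarieties of general type on abelian varieties}, Tohoku Math. J. 71 (2019).

\bibitem[Yau]{Yau} S.-T. Yau, {\em On the Ricci curvature of a compact K\"ahler manifold and the complex Monge--Amp\`ere equation, I}, Comm. Pure Appl. Math. 31 (1978).

\end{thebibliography}

\end{document}
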